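\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=2.3cm]{geometry}
\usepackage{amssymb,mathtools}
\newtheorem{mthm}{Theorem}
\newtheorem*{mcor}{Corollary}
\newtheorem*{question}{Question}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\ddb}{\partial\bar\partial}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}
\title[Calabi--Yau metrics on affine space]{Calabi--Yau metrics on affine space without slowly growing holomorphic functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The examples of Li, Conlon--Rochon and Sz\'ekelyhidi of complete Calabi--Yau metrics on $\CC^n$ with Euclidean volume growth have asymptotic cones that split off a factor $\CC$. We show that no dimension-free form of this property holds in general: (i) for every even $n\geq6$ we construct such a metric on $\CC^n$ whose asymptotic cone has no Euclidean factor, and for which every non-constant holomorphic function has growth order greater than $2n/(n+4)$; (ii) for every $D$ and all large $n$ there is such a metric for which every holomorphic function of growth order at most $D$ is constant. The proof of (i) is a direct construction. For (ii) we find K-polystable degenerations of spaces of matrices and apply a recent existence theorem of J.~Liu.
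\end{abstract}
\maketitle

\section{Introduction}

A \emph{Calabi--Yau metric} is a Ricci-flat K\"ahler metric. A complete Calabi--Yau manifold of complex dimension $n$ has \emph{Euclidean volume growth} if its balls of radius $r$ have volume at least $cr^{2n}$. Its tangent cones at infinity are then metric cones. The work of Donaldson--Sun~\cite{DS}, Conlon--Hein~\cite{CH} and Sun--Zhang~\cite{SZ} relates these cones to algebraic degenerations of the manifold, which are determined by the growth of holomorphic functions. In the other direction, J.~Liu~\cite{Liu} has recently shown that every degeneration of this kind to a Calabi--Yau cone comes from a metric.

It remains to find out which cones occur for a given manifold. This is the first step of the classification scheme proposed in~\cite[\S6]{SZ}, and its basic case is $\CC^n$.

\subsection{Calabi--Yau metrics on $\CC^n$}
Tian conjectured that a complete Calabi--Yau metric on $\CC^n$ with Euclidean volume growth is flat. Counterexamples for $n\geq3$ were found by Li~\cite{Li}, Conlon--Rochon~\cite{CR} and Sz\'ekelyhidi~\cite{Sz}; see also~\cite{Chiu1}. They write $\CC^n$ as a graph $\{z+f(x)=0\}$ and degenerate it to $\CC\times\{f=0\}$. The coordinate $z$ grows linearly, and it survives as a flat factor of the cone. All the examples on $\CC^n$ that we have found in the literature have such a factor. This suggests the following part of the classification problem.

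\begin{question}
Does the asymptotic cone of a complete Calabi--Yau metric on $\CC^n$ with Euclidean volume growth always split off a line? If not, is there at least a universal $D$ such that some non-constant holomorphic function is $O(r^D)$?
\end{question}

Here $r$ is the distance from a base point. We show that both answers are negative.

\begin{mthm}[cf.\ Theorem~\ref{thm:two}]\label{main1}
For every even $n\geq6$ there is a complete Calabi--Yau metric on $\CC^n$ with Euclidean volume growth whose asymptotic cone does not split off a line. Every holomorphic function that is $O(r^{2n/(n+4)})$ for this metric is constant.
\end{mthm}

\begin{mthm}[cf.\ Theorem~\ref{thm:cones}]\label{main2}
For every $D>0$ there is an $n_0$ with the following property. For each $n\geq n_0$, there is a complete Calabi--Yau metric on $\CC^n$ with Euclidean volume growth for which every holomorphic function that is $O(r^D)$ is constant.
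\end{mthm}

On such a manifold, a harmonic function that is $O(r^{2-\varepsilon})$ is the real part of a holomorphic function~\cite{Chiu2}. That function is $O(r^2)$ by the gradient estimate. Taking $D=2$ gives:

\begin{mcor}
For all large $n$ there is a complete Calabi--Yau metric on $\CC^n$ with Euclidean volume growth for which every harmonic function that is $O(r^{2-\varepsilon})$, for some $\varepsilon>0$, is constant.
\end{mcor}

Theorem~\ref{main2} and its corollary use the main theorem of the preprint~\cite{Liu} as a black box; we state it as Theorem~\ref{thm:Liu}. Theorem~\ref{main1} does not depend on it.

\subsection{Degenerations of the space of matrices}\label{sec:family}
Let $k\geq3$ and identify $\CC^{2k}$ with the space of $2\times k$ matrices $x$, with rows $x_1,x_2$. Introduce new variables $y\in\Lambda^2\CC^k$ and $t\in\CC$, and let $\cY$ be defined by
\begin{equation}\label{eq:family}
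x_1\wedge x_2=ty,\qquad x_1\wedge y=x_2\wedge y=0,\qquad y\wedge y=0.
\end{equation}
This is the affine cone over the Grassmannian $\mathrm{Gr}(2,k+2)$. Let $Y_t$ be its fibre over $t$. For $t\neq0$ we can eliminate $y$, so that $Y_t\cong\CC^{2k}$. In $Y_0$ the new variables remain tied to $x$ by the other equations, which is what prevents them from giving a flat factor. The cone in Theorem~\ref{main1} is the metric completion of $Y_0\cap\{x\neq0\}$.

For Theorem~\ref{main2} we use $p\times q$ matrices and divide each $i\times i$ minor by $t^{i-1}$.

\subsection{Overview of the proof}
In \S\ref{sec:two} the symmetry group $U(2)\times U(k)$ reduces the Monge--Amp\`ere equation to two real variables, and the cone metric to an ordinary differential equation. We smooth the cone potential along its singular set by inserting the Stenzel potential of $\mathrm{SL}_2(\CC)$. We then solve Dirichlet problems on large domains. An explicit barrier controls the solutions, and Savin's small perturbation theorem turns this into control of the metrics.

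In \S\ref{sec:general} we check the K-polystability of the cones by a barycentre criterion. When $q\to\infty$, this criterion becomes an inequality for the smallest eigenvalues of a Gaussian matrix, which we prove by induction. The least degree of a non-constant function on the cone tends to $p$.

\subsection{Connection to earlier constructions}
Gluing Stenzel metrics~\cite{St} into a singular cone is the method of~\cite{Li,CR,Sz}. It was carried out on symmetric spaces of rank two by Biquard--Delcroix~\cite{BD} and, with horospherical cones, by Nghiem~\cite{Ng2}. The latter is the work closest to \S\ref{sec:two}. Singular cones that are not products also appear in~\cite{CCR}. The existence of the cone metric in \S\ref{sec:cone} is a special case of~\cite{Ng1}; we derive it because we need its expansions. Barriers made from powers of distance functions are used in~\cite{Joyce}, and Savin's theorem is applied to Calabi--Yau metrics on $\CC^n$ in~\cite{Sz2}.

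The degenerations in \S\ref{sec:general} come from the symbolic powers of the ideal of $2\times2$ minors~\cite{DEP}, and are partial contractions in the sense of Popov~\cite{Po}. The barycentre criterion, and the study of invariant Calabi--Yau metrics on spherical manifolds through invariant valuations, are due to Nghiem~\cite{Ng3}, following work of Delcroix on Fano varieties.

\subsection*{Notation and conventions}
We put $\omega_\varphi=\frac{\sqrt{-1}}2\ddb\varphi$ and $\MA(\varphi)=\det(\varphi_{i\bar j})$, and abbreviate plurisubharmonic to psh. A manifold has \emph{asymptotic cone} $Y$ if its rescalings converge to $Y$ in the pointed Gromov--Hausdorff sense, with the complex structures converging on the dense smooth locus. The letters $c,C$ denote positive constants that may change from line to line, and $f\asymp g$ means $cg\leq f\leq Cg$.

\section{The rank two examples}\label{sec:two}

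\subsection{Statement}
Throughout this section $k\geq3$, $n=2k$, and $V$ is the space of $2\times k$ matrices. Put $Y^\circ=Y_0\cap\{x\neq0\}$. This is a vector bundle over the manifold of matrices of rank one, so it is smooth and connected.

\begin{theorem}\label{thm:two}
There are real numbers $\alpha,\beta$ with
\begin{equation}\label{eq:range}
2\alpha+(k-1)\beta=n,\qquad \frac{2k}{k+2}<\beta<\frac{2k}{k+1}<\alpha<\frac{3k}{k+2}
\end{equation}
such that the following statements hold.
\begin{enumerate}
\item $Y^\circ$ has a Calabi--Yau cone metric whose dilations are $(x,y)\mapsto(r^\alpha x,r^\beta y)$.
\item There is a smooth strictly psh function $\varphi$ on $V$ with $\MA(\varphi)=1$ such that $\omega_\varphi$ is complete, has Euclidean volume growth, and has the completion of $Y^\circ$ as its asymptotic cone.
\item This cone does not split off a line. A holomorphic function on $V$ that is $O(r^D)$ with $D<\beta$ is constant.
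\end{enumerate}
\end{theorem}

Since $2k/(k+2)=2n/(n+4)$, this implies Theorem~\ref{main1}.

For $X\in V$ let $\lambda_1\geq\lambda_2$ be the eigenvalues of $XX^*$, and put
\[
t_i=\log\lambda_i,\qquad \theta=t_1-t_2,\qquad \tau=t_1+t_2=\log|X_1\wedge X_2|^2 .
\]
We call $\{\lambda_1=\lambda_2\}$ the \emph{wall}.

\begin{lemma}\label{lem:Levi}
Let $u$ be a function of $(t_1,t_2)$, and write $u_i=\partial u/\partial t_i$. At a diagonal matrix with $\lambda_1>\lambda_2>0$, the complex Hessian of $u$ is block diagonal. The blocks are $(u_{ij}/\sqrt{\lambda_i\lambda_j})$, two copies of $(u_1-u_2)/(\lambda_1-\lambda_2)$, and $k-2$ copies of each of $u_1/\lambda_1$ and $u_2/\lambda_2$.
\end{lemma}

\begin{proof}
We may take the diagonal entries to be $\sqrt{\lambda_i}$. The diagonal unitary matrices fixing the point act on the off-diagonal entries by distinct non-trivial characters. This gives the block form, and the first block is clear. Adding $\varepsilon$ to $X_{12}$ or $X_{21}$ increases $\lambda_1+\lambda_2$ by $|\varepsilon|^2$ and fixes $\lambda_1\lambda_2$. Adding $\varepsilon$ to $X_{ij}$ with $j\geq3$ increases $\lambda_i$ by $|\varepsilon|^2$. These give the other blocks.
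\end{proof}

Let $D^2u$ be the real Hessian in $(\theta,\tau)$. After a change of basis that depends only on the point, the blocks become $D^2u$, $u_\theta$ (twice) and $u_\tau\pm u_\theta$ ($k-2$ times each). Also
\begin{equation}\label{eq:MA}
\MA(u)=\frac{\det(u_{ij})(u_1-u_2)^2(u_1u_2)^{k-2}}{(\lambda_1-\lambda_2)^2(\lambda_1\lambda_2)^{k-1}}
=\frac{4\det(D^2u)\,u_\theta^2\,(u_\tau^2-u_\theta^2)^{k-2}}{e^{k\tau}\sinh^2(\theta/2)}.
\end{equation}

\subsection{The cone}\label{sec:cone}
Given $\alpha$, define $\beta$ by the equality in~\eqref{eq:range}, and put
\[
\Pi(z)=\frac1{(\alpha\beta)^2}\Big(\frac z\alpha\Big)^2\Big(\frac{1-z}\beta\Big)^{k-2}\Big(\frac z\alpha+\frac{1-z}\beta\Big)^{k-2},\qquad
E(z)=\int_0^z(2\alpha-n\zeta)\Pi(\zeta)\,d\zeta .
\]
The density $z^2(1-z)^{k-2}$ on $[0,1]$ has mean $3/(k+2)$. If $\alpha=2k/(k+1)$, then $\beta=\alpha$ and $2\alpha/n<3/(k+2)$, so $E(1)<0$. If $\alpha=3k/(k+2)$, then $2\alpha/n=3/(k+2)$ and the last factor of $\Pi$ is strictly decreasing, so $E(1)>0$. We fix an $\alpha$ between these values with $E(1)=0$. Then~\eqref{eq:range} holds, and $E>0$ on $(0,1)$. Set
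\begin{equation}\label{eq:kappa}
\kappa=2\alpha-\beta,\quad m=\tfrac23\kappa,\qquad\text{so that}\qquad n=\kappa+k\beta,\quad 1<m<\tfrac83 .
\end{equation}

\begin{remark}
For $k=3$ the equation $E(1)=0$ is $\alpha^2-12\alpha+18=0$. Hence $\alpha=6-3\sqrt2$ and $\beta=3\sqrt2-3$. Since $\alpha/\beta=\sqrt2$, the cone is irregular.
\end{remark}

The function $E/\Pi$ is analytic on $[0,1]$. It has simple zeros at $0$ and $1$, with derivatives $2\alpha/3$ and $-\beta$. Let $z\colon\RR\to(0,1)$ solve $z'(\sigma)=E(z)/\Pi(z)$. By separating variables, $z$ is an analytic function of $e^{2\alpha\sigma/3}$ with a simple zero at $0$. The same is true of $1-z$ as a function of $e^{-\beta\sigma}$. The function $f=(2\alpha\sigma-\log E(z))/n$ satisfies
\[
f'=z,\qquad f''\,\Pi(f')=e^{2\alpha\sigma-nf}.
\]
Define
\[
U=\exp\big(\tau/\beta+f(\sigma)\big),\qquad \sigma=t_1/\alpha-\tau/\beta .
\]
Then $U_1-U_2=Uz/\alpha$ and $U_2=U(1-z)/\beta$, and $(U_{ij})$ is positive definite with determinant $U^2f''/(\alpha\beta)^2$. Thus $U$ is strictly psh where $0<\theta<\infty$, and~\eqref{eq:MA} gives
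\begin{equation}\label{eq:MAU}
\MA(U)=(1-\lambda_2/\lambda_1)^{-2}.
\end{equation}
Put $A=e^{\tau/\beta}$ and $w_*=e^{2\alpha\sigma/3}=A^{-\kappa/3}e^{\theta/3}$. Since $E$ vanishes to order $3$ at $0$ and to order $k-1$ at $1$, we can write
\begin{equation}\label{eq:FG}
U=A\,F(w_*)=\lambda_1^{1/\alpha}\,G\big(e^\tau\lambda_1^{-\beta/\alpha}\big),
\end{equation}
where $F$ and $G$ are analytic and positive on $[0,\infty)$. Their derivatives are positive on $[0,\infty)$ too, because $f'=z$ and the zeros above are simple. It follows that $U$ is continuous and proper on $V$, with $U(0)=0$. It is smooth and satisfies~\eqref{eq:MAU} everywhere off the wall.

\begin{proof}[Proof of Theorem~\ref{thm:two}(1)]
For $r>0$ define an isomorphism
\[
\iota_r\colon V\to Y_t,\qquad \iota_r(X)=(r^{-\alpha}X,\ r^{-\beta}X_1\wedge X_2),\qquad t=r^{-\kappa}.
\]
Where $x_{11}\neq0$, the functions $x_{11},\dots,x_{1k},x_{21},y_{12},\dots,y_{1k}$ are coordinates on every $Y_t$. Let $\Omega$ be the product of their differentials divided by $x_{11}^{k-1}$. Then $\iota_r^*\Omega=r^{-n}dX$. The other entries of $x$ give similar charts.

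Extend $U$ to $\cY$ by the formula $\lambda_1(x)^{1/\alpha}G(|y|^2\lambda_1(x)^{-\beta/\alpha})$. It is smooth near $Y^\circ$, and $U\circ\iota_r=r^{-2}U$. Letting $r\to\infty$ in~\eqref{eq:MAU}, we find that $U$ is psh on $Y^\circ$ and that its Monge--Amp\`ere density with respect to $\Omega$ is $1$. Hence $\omega_U$ is a Calabi--Yau metric on $Y^\circ$.

The holomorphic vector field $\alpha x\partial_x+\beta y\partial_y$ sends $U$ to $U$. Differentiating shows that it is the gradient of $U$. Therefore $|\partial U|^2=U$, and $\omega_U$ is a cone metric with radius $\sqrt U$ and the stated dilations.
\end{proof}

\subsection{The approximate solution}
The function $U$ has a corner along the wall. We remove it by replacing $e^{\theta/3}$ with the Stenzel potential $h$, defined by
\[
h'(\theta)=\tfrac13(2\sinh\theta-2\theta)^{1/3},\qquad h(\theta)-e^{\theta/3}\to0\quad\text{as }\theta\to\infty .
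\]
The function $h$ is even, analytic and strictly convex, and
\begin{equation}\label{eq:h}
h'^2h''=\tfrac4{81}\sinh^2(\theta/2),\qquad h>e^{\theta/3},\qquad h^{(j)}=3^{-j}e^{\theta/3}\big(1+O((1+\theta)e^{-\theta})\big)
\end{equation}
for $\theta\geq0$ and each $j\geq0$. In particular $h''\asymp h$. Put $a=h'/h$ and $b=h'^2/(hh'')$. Then
\begin{equation}\label{eq:ab}
|a^2-\tfrac19|+|b-1|\leq Ch^{-2},\qquad
b=\frac{(2\sinh\theta-2\theta)^{4/3}}{h\,(2\cosh\theta-2)}\leq\frac{\sinh\theta-\theta}{\cosh\theta-1}\leq1 .
\end{equation}

Let $w=A^{-\kappa/3}h(\theta)$, with $w=\infty$ on matrices of rank at most one. Since $\cosh(\theta/2)=\frac12|X|^2e^{-\tau/2}$, the function $w$ is smooth on all matrices of rank two. Choose a smooth $\chi\colon\RR\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. For a small $\delta>0$ set
\begin{equation}\label{eq:Phi}
\Phi=\chi(w/\delta)\,AF(w)+\big(1-\chi(w/\delta)\big)\,U .
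\end{equation}
The part of the wall where $w\geq\delta$ is bounded, so $\Phi$ is smooth outside a compact set. We use the weights
\[
\hat w=\min\{w,\delta\},\qquad \rho=(\Phi\hat w)^{1/2},\qquad \mathsf e=\Phi^{-m}\hat w^{-3/2}.
\]
Here $\rho$ is the local length scale and $\mathsf e$ bounds the error. Since $h\geq1$, we have $\mathsf e\leq C\Phi^{-\kappa/6}$ near infinity, so $\mathsf e\to0$. From now on norms are taken with respect to $(\Phi_{i\bar j})$, and $\Delta v=\Phi^{i\bar j}v_{i\bar j}$.

\begin{prop}\label{prop:approx}
If $\delta$ is small, then outside a compact set $\Phi$ is strictly psh, $\rho$ is uniformly Lipschitz, and
\[
|\MA(\Phi)-1|\leq C\mathsf e,\qquad |\partial\Phi|^2\leq2\Phi,\qquad 0\leq\Phi-U\leq C\Phi^{1-\kappa/3}.
\]
\end{prop}

\begin{proof}
The last estimate holds because $F$ is increasing, $h-e^{\theta/3}$ is positive and bounded, and $\Phi\asymp A$ where $w\leq2\delta$. For the others we consider two regions.

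\emph{The region $w\leq\delta$.} Let $L=\frac1\beta(1-\frac\kappa3w\frac d{dw})$. Then
\begin{equation}\label{eq:derivs}
\begin{gathered}
\Phi_\theta=AawF',\qquad \Phi_\tau=A\,LF,\\
\Phi_{\theta\theta}=A\tfrac{h''}hw(F'+bwF''),\qquad \Phi_{\theta\tau}=Aaw(LF)',\qquad \Phi_{\tau\tau}=A\,L^2F .
\end{gathered}
\end{equation}
For small $\delta$ the matrix $D^2\Phi$ is comparable to $\mathrm{diag}(Aw,A)$, and $\Phi_\tau\pm\Phi_\theta\asymp A$. So $\Phi$ is psh. By~\eqref{eq:MA}, \eqref{eq:kappa} and~\eqref{eq:h}, we have $\MA(\Phi)=H(w,a^2,b)$, where
\[
H=\tfrac{16}{81}\Big[(F'+bwF'')L^2F-bw\big((LF)'\big)^2\Big]F'^2\Big[(LF)^2-a^2w^2F'^2\Big]^{k-2}.
\]
The same calculation with $e^{\theta/3}$ in place of $h$ gives $\MA(U)=H(w_*,\frac19,1)(1-e^{-\theta})^{-2}$. Comparing with~\eqref{eq:MAU}, we get $H(w,\frac19,1)=1$ for all $w\geq0$. Moreover, $H(0,a^2,b)$ does not depend on $a$ or $b$. Hence~\eqref{eq:ab} gives
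\[
|\MA(\Phi)-1|\leq Cwh^{-2}=CA^{-m}w^{-1}\leq C\mathsf e .
\]
By continuity this also holds on the wall, so $\Phi$ is strictly psh there too. Finally, \eqref{eq:derivs} gives $|\partial\Phi|^2=\Phi(1+O(w))$ and $|\partial w|^2\leq Cw/A$. Therefore $|\partial\rho|\leq C$.

\emph{The region $w\geq\delta$.} Suppose that $X\to\infty$ with $w$ bounded below, and let $r^2=U(X)$. By~\eqref{eq:FG}, the points $\iota_r(X)$ subconverge to a point of $Y^\circ$. We claim that, in the charts of \S\ref{sec:cone} and on compact subsets,
\begin{equation}\label{eq:conv}
r^{-2}\Phi\circ\iota_r^{-1}-U|_{Y_t}=O(r^{-2m})\quad\text{in every }C^j\text{ norm}.
\end{equation}
Indeed, the left-hand side vanishes where $w_*\geq2\delta$. Elsewhere $y\neq0$ and $\theta=2\kappa\log r+\log(\lambda_1(x)^2/|y|^2)$. Thus $w/w_*-1$ and its derivatives are $O(r^{-2\kappa}\log r)$ by~\eqref{eq:h}, which proves the claim. The remaining assertions follow from~\eqref{eq:conv}, from~\eqref{eq:MAU} with $\lambda_2/\lambda_1=O(r^{-2\kappa})$, and from $|\partial U|^2=U$ on $Y^\circ$.
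\end{proof}

We now change $\Phi$ on a compact set so that it is smooth, strictly psh and at least $1$ on all of $V$. To do so, compose it with a convex non-decreasing function that is constant up to a large value and is the identity near infinity. Then add a small multiple of $|X|^2$, cut off far away.

\begin{prop}\label{prop:barrier}
If $\delta$ is small and $S$ is large, then $\psi_0=(\Phi+S)^{1-m}$ satisfies
\[
\Delta\psi_0\leq-c\Phi^{-m},\qquad |\ddb\psi_0|\leq C\Phi^{-m}
\]
on $V$. Moreover, there is a smooth function $\psi$ on $V$ with
\[
\psi_0\leq\psi\leq C\rho^2\mathsf e,\qquad \Delta\psi\leq-c\,\mathsf e,\qquad |\ddb\psi|\leq C\mathsf e .
\]
\end{prop}

\begin{proof}
Choose $S$ so that $|\partial\Phi|^2\leq2(\Phi+S)$ everywhere. We have
\[
\Delta\psi_0=(m-1)(\Phi+S)^{-m}\Big(\frac{m|\partial\Phi|^2}{\Phi+S}-n\Big),
\]
and $2m<16/3<n$. This proves the assertions about $\psi_0$.

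On $\{w\leq\delta\}$ consider $v=A^{1-m}w^{-1/2}$. Then $v_\theta=-\frac12av$ and $v_{\theta\theta}=\frac{h''}h(\frac34b-\frac12)v$, while $v_\tau$, $v_{\theta\tau}$ and $v_{\tau\tau}$ are $O(v)$. Taking the trace block by block and using~\eqref{eq:derivs}, we obtain
\[
\Delta v=A^{-m}w^{-3/2}\Big(\frac{\frac34b-\frac32}{F'(0)}+O(w)\Big),\qquad |\ddb v|\leq CA^{-m}w^{-3/2}.
\]
Since $b\leq1$, this gives $\Delta v\leq-c\,\mathsf e$ for small $\delta$. Now take $\psi=\chi(2w/\delta)v+N\psi_0$. Where $w\geq\delta/2$, and on any compact set, we have $\mathsf e\asymp\Phi^{-m}$. There the second term dominates once $N$ is large.
\end{proof}

\subsection{The exact solution}
For a large regular value $R$ of $\Phi$, the domain $V_R=\{\Phi<R\}$ is bounded, smooth and strictly pseudoconvex. By~\cite[Theorem~1.1]{CKNS}, there is a strictly psh $\varphi_R\in C^\infty(\overline{V_R})$ with $\MA(\varphi_R)=1$ and with $\varphi_R=\Phi$ on $\partial V_R$.

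\begin{prop}\label{prop:C0}
We have $|\varphi_R-\Phi|\leq C\rho^2\mathsf e$ on $V_R$, with $C$ independent of $R$.
\end{prop}

\begin{proof}
The inequality of arithmetic and geometric means gives
\[
\Delta(\varphi_R-\Phi)\geq n\big(\MA(\Phi)^{-1/n}-1\big)\geq-C\mathsf e .
\]
Hence $\varphi_R-\Phi\leq C\psi$ by the maximum principle.

Next we show that $\varphi_R\geq U$. For $\varepsilon>0$, the function $(1+\varepsilon)U-\varphi_R$ has no local maximum in $V_R$. Off the wall this follows from~\eqref{eq:MAU}. At a non-zero point of the wall, $U$ has a convex corner along a smooth path with $\tau$ constant, because $F'>0$. At the origin, $U=G(0)|X|^{2/\alpha}$ along lines of matrices of rank one, and $2/\alpha<2$. Since $U\leq\Phi$ on $\partial V_R$, the claim follows as $\varepsilon\to0$.

Fix a large $R_1<R$. By Proposition~\ref{prop:approx}, on $\partial V_{R_1}$ we have
\[
\varphi_R\geq\Phi-N\psi_0,\qquad\text{where } N=CR_1^{1-\kappa/3}(R_1+S)^{m-1}.
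\]
Put $\Psi=M\psi+N\psi_0$ and $\mu=M\mathsf e+N\Phi^{-m}$. Then $\Delta\Psi\leq-c\mu$ and $|\ddb\Psi|\leq C\mu$, with constants independent of $M$ and $R_1$. Where $\mu$ is small, $\Phi-\Psi$ is therefore strictly psh and
\[
\MA(\Phi-\Psi)\geq(1-C\mathsf e)(1+c\mu-C\mu^2).
\]
Outside $V_{R_1}$ we have $\mu\leq CMR_1^{-\kappa/6}+CR_1^{-\kappa/3}$. Choose first $M$ and then $R_1$ large, so that $\MA(\Phi-\Psi)\geq1$ there. The comparison principle gives $\varphi_R\geq\Phi-\Psi$ on $V_R\smallsetminus V_{R_1}$. On the fixed set $V_{R_1}$, the bound $\varphi_R\geq U\geq0$ suffices.
\end{proof}

\begin{lemma}\label{lem:charts}
Let $P_i\to\infty$ in $V$ and put $\rho_i=\rho(P_i)$. After passing to a subsequence, there are holomorphic embeddings $\gamma_i$ of a fixed ball in $\CC^n$ into $V$, and pluriharmonic functions $\ell_i$, such that:
\begin{enumerate}
\item $\gamma_i(0)=P_i$, $\Phi\circ\gamma_i\asymp\Phi(P_i)$ and $\rho\circ\gamma_i\asymp\rho_i$;
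\item $\rho_i^{-2}\Phi\circ\gamma_i-\ell_i$ is bounded in every $C^j$ norm;
\item $\det d\gamma_i=\rho_i^n$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (3) it is enough to obtain $|\det d\gamma_i|\asymp\rho_i^n$. We can then replace the first coordinate by a primitive of $\rho_i^{-n}\det d\gamma_i$ in that variable, and shrink the ball.

If $w(P_i)\geq\delta/2$, use $\iota_r^{-1}$ with $r^2=U(P_i)$, together with~\eqref{eq:conv}. Otherwise we may assume that $P_i$ is diagonal with positive entries. Denote values at $P_i$ by a bar, and put $\eta=e^{-\bar\theta/2}$ and $\varepsilon=\bar w^{1/2}$. For $z\in\CC^4$ and a $2\times(k-2)$ matrix $W$, define
\[
\gamma_i(z,W)=Z\cdot(I\mid\varepsilon W),\qquad
Z=\bar\lambda_1^{1/2}\begin{pmatrix}1+z_1&z_2\\ z_3&\dfrac{z_2z_3+\eta(1+\varepsilon z_4)}{1+z_1}\end{pmatrix}.
\]
Then $e^{\tau-\bar\tau}=|1+\varepsilon z_4|^2\det(I+\varepsilon^2WW^*)$. So $A/\bar A$ is a fixed smooth function of $(\varepsilon z_4,\varepsilon W)$, and $\varepsilon^{-2}A/\bar A$ is bounded in $C^j$ after we subtract its affine part.

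The function $2\eta\cosh(\theta/2)=\bar\lambda_1^{-1}|X|^2e^{(\bar\tau-\tau)/2}$ is bounded in $C^j$ and bounded below. As a function of $s=\cosh(\theta/2)$, the $j$th derivative of $h$ is $O(s^{2/3-j})$. Hence $w/\bar w$ is bounded in $C^j$, and it lies between $\frac12$ and $2$ on a small fixed ball. Now (1) follows, and so does (2), because
\[
\frac{\Phi}{\bar A\bar w}=F(0)\,\varepsilon^{-2}\frac A{\bar A}+\frac A{\bar A}\cdot\frac w{\bar w}\cdot\frac{F(w)-F(0)}w .
\]
Finally, $e^{\bar\theta}\asymp\bar A^\kappa\bar w^3$, and so
\[
|\det d\gamma_i|^2\asymp\bar\lambda_1^4\eta^2\varepsilon^2(\varepsilon^4e^{\bar\tau})^{k-2}=e^{\bar\theta+k\bar\tau}\bar w^{\,n-3}\asymp(\bar A\bar w)^n.\qedhere
\]
\end{proof}

We use Savin's theorem~\cite[Theorem~1.1]{Sa} in the following form. Let $\mathcal F(M,x)$ be non-decreasing in the symmetric matrix $M$, smooth and uniformly elliptic near $M=0$, and such that $\mathcal F(0,x)=0$. Then solutions of $\mathcal F(D^2v,x)=0$ on a ball that tend to zero uniformly also tend to zero in $C^2$ on a smaller ball.

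\begin{prop}\label{prop:solution}
There is a smooth strictly psh function $\varphi$ on $V$ such that $\MA(\varphi)=1$ and $|\ddb(\varphi-\Phi)|\to0$ at infinity.
\end{prop}

\begin{proof}
We claim that $|\ddb(\varphi_{R_i}-\Phi)|(P_i)\to0$ whenever $P_i\to\infty$ and $R_i/\Phi(P_i)\to\infty$. It suffices to prove this along a subsequence. In the charts of Lemma~\ref{lem:charts}, the functions $\rho_i^{-2}\Phi\circ\gamma_i-\ell_i$ subconverge smoothly to a psh function $u$ with $\MA(u)=1$. The functions $u_i=\rho_i^{-2}\varphi_{R_i}\circ\gamma_i-\ell_i$ satisfy $\MA(u_i)=1$, and they converge uniformly to $u$ by Proposition~\ref{prop:C0}. Let $\mathcal F(M,x)+1$ be the product of the positive parts of the eigenvalues of $(u_{j\bar l}(x))+M^{1,1}$, where $M^{1,1}$ is the complex Hessian corresponding to $M$. Savin's theorem, applied to $u_i-u$, proves the claim.

Fix a large $T$. By the claim, the Euclidean Laplacian of $\varphi_R$ is bounded on $\partial V_T$ as $R\to\infty$. Differentiating $\log\MA(\varphi_R)=0$ twice shows that this Laplacian is subharmonic for $\omega_{\varphi_R}$, so it is bounded on $V_T$. The equation is thus uniformly elliptic on $V_T$, and the Evans--Krylov and Schauder estimates bound all derivatives in the interior. A subsequence of the $\varphi_R$ converges smoothly on compact sets, and the limit has the required properties.
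\end{proof}

\subsection{The asymptotic cone}

\begin{proof}[Proof of Theorem~\ref{thm:two}(2)]
The metric $\omega_\varphi$ is uniformly equivalent to $\omega_\Phi$. The function $\sqrt\Phi$ is proper and Lipschitz, so the metric is complete. By~\eqref{eq:conv} and Proposition~\ref{prop:solution}, the metrics $r^{-2}\omega_\varphi$, transported by $\iota_r$, converge to $\omega_U$ uniformly on compact subsets of $Y^\circ$. Along a ray of matrices of rank one we eventually have $\Phi=G(0)|X|^{2/\alpha}$, so the length of the ray is $O(\sqrt\Phi)$. Since $Y^\circ$ is connected, each of its compact subsets corresponds to a subset of $V$ within distance $O(r)$ of the origin. In particular, the volume growth is Euclidean.

Let $Z$ be a tangent cone at infinity, taken along $r_i\to\infty$. We may assume that the Lipschitz functions $\rho/r_i$ converge to a function $\rho_\infty$ on $Z$. By the previous paragraph, the open set $\{\rho_\infty>0\}$ is identified with $Y^\circ$ by a locally isometric homeomorphism. We show that its complement $\Sigma$ is small.

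Since $\MA(\varphi)=1$, the Riemannian volume is Lebesgue measure. Its density in $(\theta,\tau)$ is a multiple of $e^{k\tau}\sinh^2(\theta/2)\leq e^{\theta+k\tau}=e^{2t_1+(k-1)\tau}$. By~\eqref{eq:FG}, on $V_T$ we have $e^{t_1}\leq CT^\alpha$ and $e^\tau\leq CT^\beta$. Hence $V_T$ has volume at most $CT^n$. Now consider the set where $\Phi\leq Cr^2$ and $\rho\leq\varepsilon r$. Its part with $w\geq\delta$ has volume at most $C(\varepsilon r)^{2n}$. On the rest we have $e^\theta\leq A^\kappa w^3$ and $w\leq C\varepsilon^2r^2/A$, so the volume is at most
\[
C\int_{A\leq Cr^2}A^n\Big(\frac{\varepsilon^2r^2}A\Big)^3d\tau\leq C\varepsilon^6r^{2n}.
\]
Every ball of radius $\varepsilon r$ has volume at least $c(\varepsilon r)^{2n}$, by Bishop--Gromov. Therefore a bounded subset of $\Sigma$ is covered by $C\varepsilon^{6-2n}$ balls of radius $\varepsilon$.

Thus $\Sigma$ is closed and nowhere dense, and its codimension one Hausdorff measure is zero. By~\cite[Theorem~3.7]{CC}, each point outside such a set is joined to almost every other point by a minimal geodesic that avoids the set. Hence $Z$ is the metric completion of $Y^\circ$.
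\end{proof}

The next lemma is standard. We will use it again in \S\ref{sec:general}.

\begin{lemma}\label{lem:growth}
Let a complete Calabi--Yau manifold with Euclidean volume growth have asymptotic cone $Y$. Suppose that the Reeb flow of $Y$ lies in a compact torus of holomorphic isometries preserving the radius. Suppose also that every non-constant homogeneous holomorphic function on the smooth locus of $Y$ has degree at least $\beta>1$. Then $Y$ does not split off a line, and every holomorphic function on the manifold that is $O(r^D)$ with $D<\beta$ is constant.
\end{lemma}

\begin{proof}
A splitting gives a function $s$ with non-zero parallel gradient on the smooth locus. Since $\nabla(r\partial_r)$ is the identity, the function $\partial s(r\partial_r)$ has differential $\partial s$. So it is holomorphic, non-constant and homogeneous of degree one, which is impossible.

Now let $g\neq0$ be holomorphic and $O(r^D)$, and suppose that it vanishes at the base point. Let $M(r)$ be the supremum of $|g|$ on the ball of radius $r$, and choose $D'>0$ with $D<D'<\beta$. Since $M(r)r^{-D'}\to0$, there are $r_i\to\infty$ at which this function attains its maximum over $[r_i,\infty)$. By the Cheng--Yau gradient estimate, the functions $g/M(r_i)$ subconverge to a continuous function $g_\infty$ on $Y$. It is holomorphic on the smooth locus and is $O(r^{D'})$. It vanishes at the vertex and its modulus has supremum $1$ on the unit ball. Its Fourier components for the torus are homogeneous and $O(r^{D'})$, hence constant. So $g_\infty$ is constant, a contradiction.
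\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:two}(3)]
Use the torus that rotates $x$ and $y$ separately. Consider a non-zero holomorphic function on $Y^\circ$ of weight $(i,j)$. We have $j\geq0$, because $Y^\circ$ contains the zero section $\{y=0\}$. If we fix $y$ and the row space of $x$, then $x$ ranges over $\CC^2\smallsetminus\{0\}$, so $i\geq0$ by Hartogs' theorem. If $i=j=0$, the function descends to $\mathbb P^1\times\mathbb P^{k-1}$ and is constant. Otherwise its degree is $i\alpha+j\beta\geq\beta>1$. Apply Lemma~\ref{lem:growth}.
\end{proof}

\section{Matrices of arbitrary rank}\label{sec:general}

\subsection{Statement}
Let $2\leq p<q$ and $n=pq$. Let $R$ be the ring of polynomial functions on $p\times q$ matrices, with the action of $G=\mathrm{GL}_p\times\mathrm{GL}_q$. By Cauchy's formula, $R=\bigoplus R_\lambda$ is a sum of distinct irreducible modules indexed by the partitions $\lambda=(\lambda_1\geq\dots\geq\lambda_p\geq0)$. For $\beta,\gamma>0$ and $f=\sum f_\lambda\in R$, put
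\[
\xi(\lambda)=\beta\lambda_1+\gamma\sum_{i=2}^p(\lambda_1-\lambda_i),\qquad d(f)=\max\{\xi(\lambda):f_\lambda\neq0\}.
\]
Every non-constant polynomial has $d(f)\geq\beta$.

\begin{theorem}\label{thm:cones}
Fix $p\geq2$. For all large $q$ there are $\beta,\gamma>0$, with $\beta\to p$ and $\gamma\to1/p$ as $q\to\infty$, such that the following statements hold.
\begin{enumerate}
\item The function $-d$ is a valuation, and $Y=\Spec\mathrm{gr}_dR$ is a normal affine variety with Gorenstein canonical singularities.
\item The variety $Y$ has a Calabi--Yau cone metric for which the functions in $R_\lambda$ are homogeneous of degree $\xi(\lambda)$.
\end{enumerate}
\end{theorem}

To pass from cones to complete metrics, we need the following case of the main theorem of~\cite{Liu}.

\begin{theorem}[J.~Liu]\label{thm:Liu}
Let $X=\Spec R$ be a smooth affine variety with trivial canonical bundle. Let $-d$ be a valuation on $R$ that is negative on non-constant functions. Suppose that $Y=\Spec\mathrm{gr}_dR$ is a normal affine variety with klt singularities, and that it has a Calabi--Yau cone metric whose dilations induce the grading by $d$. Then $X$ has a complete Calabi--Yau metric with Euclidean volume growth and asymptotic cone $Y$.
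\end{theorem}

\begin{proof}[Proof of Theorem~\ref{main2}, assuming Theorem~\ref{thm:cones}]
Choose an integer $p>\max\{D,1\}$. For large $q$ we have $\beta>\max\{D,1\}$. So Theorem~\ref{thm:Liu} and Lemma~\ref{lem:growth} give the required metric on $\CC^{pq}$. The same holds on $\CC^{(p+1)q'}$ for large $q'$. Every large $n$ can be written as $pq+(p+1)q'$ with $q$ and $q'$ both large. For the product metric, a holomorphic function that is $O(r^D)$ is constant along each factor, and hence constant.
\end{proof}

\subsection{The cones and their symmetries}
Let $\Delta_i$ be the leading $i\times i$ minor. The highest weight vector of $R_\lambda$ is $\prod\Delta_i^{\lambda_i-\lambda_{i+1}}$, where $\lambda_{p+1}=0$. Put $\sigma_i=e_i-e_{i+1}\in\mathbb Z^p$. If $R_\nu$ occurs in $R_\lambda R_\mu$, then $\lambda+\mu-\nu$ is a sum of the $\sigma_i$; we call it a \emph{tail}. Since
\[
\xi(\sigma_1)=\beta+p\gamma>0,\qquad \xi(\sigma_2)=\dots=\xi(\sigma_{p-1})=0,
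\]
the filtration by $d$ is multiplicative. The product in $\mathrm{gr}_dR$ keeps exactly the components whose tails do not involve $\sigma_1$. Hence $\mathrm{gr}_dR\cong\cR/t\cR$, where
\[
\cR=\bigoplus_\lambda t^{-(\lambda_2+\dots+\lambda_p)}R_\lambda[t]\subset R[t,t^{-1}].
\]

\begin{proof}[Proof of Theorem~\ref{thm:cones}(1)]
Put $\delta_i=\Delta_i/t^{i-1}$. The invariants of a maximal unipotent subgroup of $G$ in $\cR$ and $\cR/t\cR$ are the polynomial rings $\CC[t,\delta_1,\dots,\delta_p]$ and $\CC[\delta_1,\dots,\delta_p]$. Finite generation, integrality, normality and rational singularities can all be checked on these invariants~\cite{Po}. So both rings have all four properties. In particular, $-d$ is a valuation.

The element $t$ is prime and $\cR[t^{-1}]$ is factorial, so $\cR$ is factorial by Nagata's criterion. It is also Cohen--Macaulay, and hence Gorenstein with trivial canonical module. Therefore $Y$ is Gorenstein with rational singularities, and so it is canonical.
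\end{proof}

The coordinate ring of $Y$ is multiplicity free, so $Y$ is a spherical cone. Its weight cone is $\mathcal C=\{\lambda_1\geq\dots\geq\lambda_p\geq0\}\subset\RR^p$. By Weyl's dimension formula, its Duistermaat--Heckman density is proportional to
\[
\pi(\lambda)=\prod_{i<j}(\lambda_i-\lambda_j)^2\prod_i\lambda_i^{q-p},
\]
which has degree $n-p$. We need two more invariants. The first is the cone $\mathcal T$ spanned by the tails of $\CC[Y]$; it is dual to the negative of the valuation cone. The second is the weight $\varpi$ of the Borel eigenfunction that cuts out the standard anticanonical divisor of $Y$. See~\cite{Tim} for these notions.

\begin{lemma}\label{lem:data}
The cone $\mathcal T$ is spanned by $\sigma_2,\dots,\sigma_{p-1}$, and $\varpi_i=p+q+1-2i$.
\end{lemma}

\begin{proof}
We have seen that $\mathcal T$ is contained in this cone. For $2\leq i\leq p-1$, the Desnanot--Jacobi identity writes $\Delta_{i-1}\Delta_{i+1}$ as a quadratic expression in $i\times i$ minors. So $\sigma_i$ is a tail of $R$, and it survives in $\CC[Y]$.

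Where all $\Delta_i$ are non-zero, write $X=L\,\mathrm{diag}(d_1,\dots,d_p)\,N$. Here $d_i=\Delta_i/\Delta_{i-1}$, the $p\times p$ matrix $L$ is lower unitriangular, and the $p\times q$ matrix $N$ is upper unitriangular. The entries of $L$ and $N$ are ratios of minors of equal size. They are therefore regular on the open subset $\{\prod\delta_i\neq0\}$ of $\Spec\cR$. They identify this set, equivariantly, with the product of a unipotent group and $\Spec\CC[t,\delta_1^{\pm1},\dots,\delta_p^{\pm1}]$. On each fibre over the $t$-line, the standard anticanonical divisor is the polar divisor of
\[
\Omega_0=dL\wedge dN\wedge\bigwedge_i d\log\delta_i .
\]
A generator of the relative canonical module of $\cR$ is $\Omega_0$ times a unit on this open set, that is, a multiple of a monomial in the $\delta_i$. The weight of this monomial is $\varpi$, and we may compute it at $t=1$. There $dX=\pm\prod d_i^{\,p+q+1-2i}\,\Omega_0$.
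\end{proof}

\subsection{K-stability of the cones}
We use the following part of~\cite[Theorem~A]{Ng3}.

\begin{theorem}[Nghiem]\label{thm:Ng}
Let $Y$ be an $n$-dimensional $\mathbb Q$-Gorenstein spherical cone with Reeb vector $\xi$. Let $\bar\lambda$ be the barycentre of $\{\lambda\in\mathcal C:\xi(\lambda)=n\}$ for the Duistermaat--Heckman measure. If $\bar\lambda-\varpi$ lies in the relative interior of $\mathcal T$, then $Y$ has a Calabi--Yau cone metric with Reeb vector $\xi$.
\end{theorem}

Our $\xi$ vanishes on $\mathcal T$ and is positive on $\mathcal C\smallsetminus\{0\}$, so it is a Reeb vector. Let $\EE$ denote expectation for the probability measure on $\mathcal C$ proportional to $e^{-\xi(\lambda)}\pi(\lambda)\,d\lambda$. By homogeneity, $\EE\,\xi(\lambda)=n$ and $\bar\lambda=\EE\lambda$. We impose $\xi(\varpi)=n$, that is,
\begin{equation}\label{eq:beta}
\beta=\frac{pq-\gamma p(p-1)}{p+q-1}.
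\end{equation}
Put $y_j=\lambda_1-\lambda_{j+1}$ for $1\leq j\leq p-1$, and note that $\varpi_1-\varpi_{j+1}=2j$. We claim that the hypothesis of Theorem~\ref{thm:Ng} follows from
\begin{equation}\label{eq:cond}
\EE(y_1+\dots+y_{p-1})=p(p-1),\qquad \EE(y_1+\dots+y_j)<j(j+1)\quad(1\leq j\leq p-2).
\end{equation}
Indeed, the equality and $\xi(\bar\lambda)=\xi(\varpi)$ give $\bar\lambda_1=\varpi_1$. The sum of the first $j+1$ entries of $\bar\lambda-\varpi$ is then $j(j+1)-\EE(y_1+\dots+y_j)$. This vanishes for $j=p-1$, and for smaller $j$ it is the coefficient of $\sigma_{j+1}$ in $\bar\lambda-\varpi$.

The strict inequalities will come from the next lemma.

\begin{lemma}\label{lem:Gauss}
Let $Z$ be an $N\times(N+2)$ matrix of independent standard complex Gaussian variables. Let $s_j(Z)$ be the sum of the $j$ smallest eigenvalues of $ZZ^*$, and put $c_{N,j}=\EE s_j(Z)/\EE|Z|^2$. Then
\[
c_{N,j}<\frac{j(j+1)}{N(N+1)}\qquad\text{for }1\leq j<N .
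\]
\end{lemma}

\begin{proof}
Let $g$ be the first row of $Z$. Project the other rows to $g^\perp$ and write them in an orthonormal basis that depends only on $g$. This gives an $(N-1)\times(N+1)$ Gaussian matrix $Z'$. It is independent of $g$ and of the components of the other rows along $g$.

The matrix $Z'Z'^*$ is a Schur complement of $ZZ^*$, so its inverse is a principal submatrix of $(ZZ^*)^{-1}$. Cauchy interlacing gives $s_j(Z)\leq s_j(Z')$, and the inequality is strict almost surely. By symmetry among the rows,
\[
\EE s_j(Z)=N\,\EE\frac{|g|^2s_j(Z)}{|Z|^2}<N\,\EE\frac{|g|^2s_j(Z')}{|Z|^2}=Nc_{N-1,j}\,\EE\frac{|g|^2|Z'|^2}{|Z|^2}.
\]
The last step holds because $Z'/|Z'|$ is independent of the three norms.

The variable $|Z|^2$ is a sum of $M=N(N+2)$ independent exponential variables of mean one. Of these, $N+2$ make up $|g|^2$ and another $N^2-1$ make up $|Z'|^2$. The moments of the Dirichlet distribution give
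\[
\EE\frac{|g|^2|Z'|^2}{|Z|^2}=\frac{(N+2)(N^2-1)}{M+1}=(N+2)\frac{N-1}{N+1}.
\]
Hence $c_{N,j}<\frac{N-1}{N+1}c_{N-1,j}$. Since $c_{j,j}=1$, the result follows by induction on $N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cones}(2)]
Let $\gamma\in[\frac1{2p},\frac2p]$ and define $\beta$ by~\eqref{eq:beta}. Then $\beta\to p$ as $q\to\infty$, uniformly in $\gamma$. Write $l=q-p$. After integrating out $\lambda_1$, the density of $0\leq y_1\leq\dots\leq y_{p-1}$ is proportional to
\[
e^{-\gamma\sum y_j}\prod_jy_j^2\prod_{i<j}(y_i-y_j)^2\cdot K(y),\qquad K(y)=\EE\prod_j\big(1-y_j/T\big)_+^{\,l}.
\]
Here $T$ is a random variable with density proportional to $T^{pl}e^{-\beta T}$ on $(0,\infty)$. We have $0\leq K\leq1$. As $q\to\infty$, the ratio $T/l$ tends to $1$ in probability, so $K(y)\to e^{-\sum y_j}$.

Suppose that also $\gamma\to\gamma_\infty$. By dominated convergence, the moments of $y$ converge to those of the density proportional to
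\[
e^{-(1+\gamma_\infty)\sum y_j}\prod_jy_j^2\prod_{i<j}(y_i-y_j)^2 .
\]
This is the law of the eigenvalues of $(1+\gamma_\infty)^{-1}ZZ^*$, with $Z$ as in Lemma~\ref{lem:Gauss} and $N=p-1$. In particular,
\[
\EE(y_1+\dots+y_{p-1})\to\frac{p^2-1}{1+\gamma_\infty}.
\]
The limit is strictly decreasing in $\gamma_\infty$, and it equals $p(p-1)$ at $\gamma_\infty=1/p$. By the intermediate value theorem, for each large $q$ there is a $\gamma\in[\frac1{2p},\frac2p]$ for which the equality in~\eqref{eq:cond} holds. These values must tend to $1/p$. With this choice, Lemma~\ref{lem:Gauss} gives
\[
\EE(y_1+\dots+y_j)\to p(p-1)\,c_{p-1,j}<j(j+1)\qquad(1\leq j\leq p-2).
\]
So~\eqref{eq:cond} holds for all large $q$, and Theorem~\ref{thm:Ng} applies.
\end{proof}

\subsection{Further questions}
For a complete Calabi--Yau metric on $\CC^n$ with Euclidean volume growth, consider the least growth order of a non-constant holomorphic function. Let $D(n)$ be its supremum over all such metrics. Theorem~\ref{main2} says that $D(n)\to\infty$. Our proof gives no rate, because we let $q\to\infty$ with $p$ fixed. It would be interesting to decide whether~\eqref{eq:cond} can be solved for all $q>p$, and to find the order of growth of $D(n)$. We make no claim that the range of dimensions in Theorem~\ref{main1} is optimal.

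\end{document}
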